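# Higher-order uncoupled dynamics do lead to Nash equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hart and Mas-Colell showed that first-order uncoupled dynamics do not lead to Nash equilibrium. Laraki and Mertikopoulos asked whether higher-order dynamics escape such impossibility results. For general games, the known positive answers are local and tailor the dynamics to the game. We give global answers, with rules that are fixed in advance and use only a player's own payoffs.

An explicit system of damped pendulums converges to a Nash equilibrium from every initial state in an open, dense, full-measure class of finite games. No first-order payoff-based rule does so. A second rule, which is smooth and has no regret, converges from every initial state to a proper equilibrium in every finite game. Its discrete-time version needs only realized payoffs, and removes the genericity assumption from the theorem of Germano and Lugosi.

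## 1. Introduction

### The model

A game has players $1,\dots,N$. Player $k$ has $m_k$ actions, a mixed strategy $x_k\in\Delta_{m_k}$, and a payoff function $u_k$, normalized to take values in $[0,1]$. Write $X=\prod_k\Delta_{m_k}$. Her payoff vector $v_k(x)$ has entries $v_{k\alpha}(x)=u_k(\mathbf e_\alpha,x_{-k})$, where $\mathbf e_\alpha$ is a vertex of the simplex. Throughout, $|\cdot|$ is the $\ell^1$ norm.

A *learning rule* is an autonomous, finite-dimensional, locally Lipschitz system
$$\dot z=f(z,v),\qquad x=g(z),$$
that leaves its state space invariant. In a game, player $k$ runs her rule with input $v_k(x(t))$. She observes neither the strategies nor the payoffs of the others, and does not know how many others there are. In particular, the dynamics are uncoupled.

The rule is *first order* if $z=x$, and *higher order* otherwise. This payoff-based setting, used in [TS23, TS25], contains the $n$-th order replicator dynamics $y^{(n)}=v$, $x=\operatorname{softmax}(y)$ of [LM13].

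### Previous results

Hart and Mas-Colell [HM03] proved that no $C^1$ first-order uncoupled dynamic makes the unique equilibrium a hyperbolic attractor in all games near Jordan's three-player matching pennies [J93]. Laraki and Mertikopoulos [LM13] asked whether higher-order dynamics overcome this barrier, and also raised the question of no regret. Their dynamics eliminate weakly dominated strategies when started at rest, but never make a mixed equilibrium attracting.

Shamma and Arslan [SA05] stabilized Jordan's equilibrium locally. The strongest general result I know is due to Toonsi and Shamma [TS23, TS25]: every regular completely mixed equilibrium is *locally* stabilized by a higher-order rule *chosen for that game*. They also exhibit pairs of games that cannot be simultaneously stabilized, which they interpret as a lack of universality. Further obstructions appear in [AGS26].

Global convergence is known in special classes, such as potential and contractive games [S10]. In general games it is known for coupled dynamics built from the equilibria themselves [MPPS23, BPP26].

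In discrete time, randomized search gives approximate equilibria [FY06, HM06, B12]. Germano and Lugosi [GL07] obtain almost sure convergence to an exact equilibrium in generic games.

### New results

Say that $k$ *influences* $l$ at $x$ if $v_l(\cdot,x_{-k})$ is not constant on $\Delta_{m_k}$. A game is *connected* if this directed graph is strongly connected at every $x\in X$.

For an equilibrium $x^*$, let $P$ be the orthogonal projection onto the tangent space of the smallest face of $X$ containing $x^*$. As usual, $x^*$ is *regular* if every pure best reply has positive probability and $P\,Dv(x^*)$ is invertible on that tangent space. Strict equilibria are regular.

Let $\mathcal G$ be the class of connected games with at least one regular equilibrium. For each $N$ and all $m_k\ge2$, this class is open and of full measure (Lemma 5). It contains a neighborhood of Jordan's game.

**Theorem 1.** *Let the players use the pendulum rule of Section 2, which has $2m_k+3$ state variables. In every game in $\mathcal G$ the following hold.*

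*(a) From every initial state, the trajectory is bounded, and the path $x(t)$ has finite length and converges to a Nash equilibrium. Moreover, for every $k$,*
$$\int_0^\infty\big(\max_\alpha v_{k\alpha}(x(t))-u_k(x(t))\big)\,dt<\infty .$$

*(b) For every regular equilibrium, there is a nonempty open set of initial states from which play converges to it exponentially fast.*

Higher order is necessary for (a), even when no stability is demanded.

**Theorem 2.** *For any first-order rules of four players with two actions each, there are a game in $\mathcal G$ and an initial state from which play does not converge to a Nash equilibrium.*

A more elaborate rule removes every assumption on the game.

**Theorem 3.** *For all $k,m\ge1$ there is a $C^\infty$ learning rule $\mathcal R_{k,m}$ of dimension $3m$ with the following properties.*

*(a) In every finite game, if each player $k$ uses $\mathcal R_{k,m_k}$, then from every initial state play converges to a proper equilibrium. The limit depends only on the game, and convergence is uniform on compact sets of initial states.*

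*(b) Against every measurable payoff stream $v(t)\in[0,1]^m$, and from every initial state,*
$$\max_\alpha\int_0^T\big(v_\alpha-\langle x,v\rangle\big)\,dt\le o(T).$$

A proper equilibrium is perfect, so the limit uses no weakly dominated strategy.

**Corollary 4.** *Consider discrete-time repeated play in which each player knows only her own actions and realized payoffs. There is a randomized rule, depending only on the player's number of actions, under which the mixed strategies converge almost surely to a proper equilibrium in every finite game.*

These results are compatible with the known obstructions. In Theorem 1 the limiting internal state depends on the game, so no single linearized controller has to stabilize two games. Neither rule makes the entire Nash set a stationary attractor, which [MPPS23] rules out on $X$ for a degenerate game.

These are possibility theorems. I claim no efficiency, and exponential lower bounds are known in discrete models [HMa10]. Both deterministic rules break symmetry between players, by frequencies or by labels. The rule of Theorem 3 has an unbounded clock and uses small trembles as signals. The rule of Theorem 1 has no such clock and builds no model of the game.

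Sections 3, 4 and 5 are independent, and notation introduced within each is local to it.

## 2. The pendulum rule

We omit the player's index. A player with $m$ actions has fixed frequencies $\omega_0,\dots,\omega_{2m}$. **The frequencies of all players together are assumed linearly independent over $\mathbb Q$.** Square roots of distinct primes will do, as will almost every random choice.

Her state consists of
$$\psi\in(\mathbb R/2\pi\mathbb Z)^m,\quad w\in\mathbb R^m,\quad a\ge0,\quad\theta\ge16,\quad\phi\in\mathbb R/2\pi\mathbb Z .$$
Put $\varepsilon=1/\log\theta$, $s=\log\log\theta>1$ and $\delta=a/(a+s)$. Define the *tuning parameters*
$$\mu_\alpha=1+\sin(\omega_\alpha s),\qquad r_\alpha=\sin(\omega_{m+\alpha}s),\qquad p=1+\sin(\omega_0s).$$
Let $\Pi$ be Euclidean projection onto the simplex, let $\bar d$ be the barycenter, and set
$$d(\phi)=\bar d+\frac1{2m}\sum_{\alpha=1}^m\cos(\alpha\phi)\,(\mathbf e_\alpha-\bar d)\in\Delta_m .$$
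With products taken coordinatewise, the rule is
$$
\begin{gathered}
y=\mu+r\sin\psi+pw,\qquad x=(1-\delta)\,\Pi y+\delta\,d(\phi),\qquad F=v+\Pi y-y,\\[2pt]
\dot\psi=\varepsilon^2w,\qquad \dot w=\varepsilon^2(F-w),\qquad \dot a=\varepsilon(|F|-a),\qquad\dot\theta=|F|,\qquad\dot\phi=\omega_0 .
\end{gathered}\tag{1}
$$

The strategy $\Pi y$ is a best reply to the vector $y-\Pi y=v-F$, so $|F|$ measures dissatisfaction. In the time scale $\varepsilon^2dt$, the angles satisfy $\psi''+\psi'=F$. They are damped pendulums driven by payoffs. Recent dissatisfaction $a$ makes the player tremble, and accumulated dissatisfaction $\theta$ slowly retunes her pendulums.

Searching through controllers at a speed set by the error is Mårtensson's idea in adaptive control [M85]. The residual $F$ is Robinson's normal map [R92], up to sign. The term $pw$ is derivative action as in [SA05], and sinusoidal probing is used in [FKB12].

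Two difficulties remain. The players must search in step although each sees only her own error. Also, a good tuning must work from every state, not just near a rest point. Lemmas 7 and 8 resolve these.

## 3. Proof of Theorem 1

### 3.1 The class $\mathcal G$ is generic

**Lemma 5.** *For fixed $N$ and $m_1,\dots,m_N\ge2$, the class $\mathcal G$ is open and has full measure.*

*Proof.* Openness follows from compactness of $X$ and the implicit function theorem. Almost every game has only regular equilibria [H73].

A game fails to be connected only if, for some $x$ and some nonempty proper set $S$ of players, nobody in $S$ influences anybody outside $S$ at $x$. Put $n_S=\sum_{k\in S}(m_k-1)$. For fixed $x$, this imposes $n_S\sum_{l\notin S}m_l$ linear conditions on the payoffs. They are independent, as one sees on additively separable payoffs.

If at least two players lie outside $S$, the number of conditions exceeds $\dim X=n_S+n_{S^c}$. If only one does, the conditions involve only $x_S$, and their number exceeds $n_S$. In both cases the bad games form a semialgebraic set of positive codimension. ∎

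### 3.2 Bounded dissatisfaction implies convergence

Each coordinate of $F-w$ equals $-(1+p)w_\alpha$ plus a number in $[-3,3]$. Hence $w,y,F,a$ are bounded along every trajectory, and solutions exist for all time. From $\frac d{dt}|w|\le\varepsilon^2(|F|-|w|)$ and the equation for $a$, each player satisfies
$$\int_0^T\varepsilon^2|w|\le|w(0)|+\int_0^T\varepsilon^2|F|,\qquad \int_0^T\varepsilon a\le a(0)+\int_0^T\varepsilon|F| .\tag{2}$$
Let $\Theta=\sum_k\theta_k$.

**Lemma 6.** *If $\Theta$ is bounded along a trajectory, then the conclusions of Theorem 1(a) hold for that trajectory.*

*Proof.* Each $F_k$ is integrable and each $\varepsilon_k$ is bounded below. By (2), $w_k$ and $a_k$ are integrable. So are $\delta_k$ and the derivatives of $\psi_k,w_k,a_k,\theta_k$. Therefore $\dot x$ is integrable.

Since $\Pi y_k$ is a best reply to $v_k-F_k$,
$$\max_\alpha v_{k\alpha}(x)-u_k(x)\le|F_k|+\delta_k .$$
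The left side is thus integrable and convergent, so its limit is zero. ∎

### 3.3 Dissatisfaction synchronizes the players

The next lemma is a deterministic counterpart of the spread of discontent in trial-and-error learning [Y09].

**Lemma 7.** *In a connected game, if $\Theta(t)\to\infty$, then $s_k(t)-\log\log\Theta(t)\to0$ for every $k$.*

*Proof.* Fix a large $T$, and write $\Theta=\Theta(T)$ and $\ell=\log\Theta$. Integrals and total variations are over $[0,T]$ unless indicated. Positive constants $c,C$ may depend on the trajectory but not on $T$.

For $j=1,2$ we have
$$\int\varepsilon_k^j|F_k|\,dt\le\int_{16}^\Theta(\log\theta)^{-j}\,d\theta\le C\Theta/\ell^j .$$
Together with (2) and $\operatorname{Var}s_k\le\log\ell$, this gives
$$\operatorname{Var}y\le C\Theta/\ell^2,\qquad\operatorname{Var}\delta\le C\Theta/\ell .\tag{3}$$

By connectedness and compactness, there are $\eta>0$ and a finite Lipschitz partition of unity on $X$ with the following property. Each member $\chi$ has an associated strongly connected graph on the players, and every edge $k\to l$ of that graph satisfies
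$$\max_\alpha\big|v_l(\mathbf e_\alpha,x_{-k})-v_l(\bar d_k,x_{-k})\big|\ge\eta\quad\text{whenever }\operatorname{dist}(x,\operatorname{supp}\chi)\le\eta .\tag{4}$$

Write $\chi(t)=\chi(\Pi y(t))$ and $I_k=\int\chi|F_k|$. Since $\sum_k\int|F_k|=\Theta-\Theta(0)$, we can choose $\chi$ and a player $k_0$ with $I_{k_0}\ge c\Theta$. By (3), $\operatorname{Var}\chi\le C\Theta/\ell^2$.

*Step 1: a dissatisfied player trembles.* Since $a_k$ is bounded, integration by parts gives
$$I_k-\int\chi a_k=\int\chi\,(\log\theta_k)\,\dot a_k\le C\ell\,(1+\operatorname{Var}\chi)\le C\Theta/\ell .\tag{5}$$

*Step 2: large trembles are rare.* Call a time *exceptional* if some $\delta_j>\eta/(2N)$. At such a time $a_j\ge c$ and $s_j\le C$, so $\varepsilon_ja_j\ge c$. By (2), the integral of $\varepsilon_ja_j$ over the initial interval on which $s_j\le C$ is finite. Hence the exceptional times have finite total measure.

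At all other times, the profile $\bar x$ defined by $\bar x_j=(1-\delta_j)\Pi y_j+\delta_j\bar d_j$ is within $\eta$ of $\Pi y$.

*Step 3: trembling dissatisfies the neighbors.* Let $k\to l$ be an edge of the graph of $\chi$. Let $t$ be non-exceptional with $\chi(t)>0$. Freeze $y$ and $\delta$ at their values at time $t$, and let the phases run. Then $F_l$ becomes a trigonometric polynomial with frequencies in the fixed finite set
$$\Big\{\sum_jn_j\omega_{j0}:\ n_j\in\mathbb Z,\ |n_j|\le m_j\Big\}.$$
By multilinearity and rational independence, its coefficient at frequency $\alpha\omega_{k0}$ has norm
$$\frac{\delta_k}{4m_k}\,\big|v_l(\mathbf e_\alpha,\bar x_{-k})-v_l(\bar d_k,\bar x_{-k})\big| .$$

These polynomials form a finite-dimensional, translation-invariant space. So the $L^1$ norm over any unit interval is at least a constant times every coefficient. Using (4) and undoing the freezing,
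$$\int_t^{t+1}|F_l|\ge c\,\delta_k(t)-C\operatorname{Var}_{[t,t+1]}(y,\delta).$$

Multiply by $\chi(t)$ and integrate over the non-exceptional $t\in[0,T-1]$. The left side is at most $I_l+C\operatorname{Var}\chi$. On the right, use $\delta_k\ge ca_k/\log\ell$, (3) and (5). The omitted times cost $O(1)$. We obtain
$$I_l\ge\frac{c}{\log\ell}\,I_k-\frac{C\Theta}{\ell}.$$

Every player $l$ is reached from $k_0$ in fewer than $N$ steps. Therefore
$$\Theta\ge\theta_l(T)\ge I_l\ge\frac{c\,\Theta}{(\log\ell)^{N}}-\frac{C\Theta}{\ell}.$$
It follows that $\log\theta_l(T)/\log\Theta\to1$, which is the claim. ∎

### 3.4 A regular equilibrium creates a global trap

For $S,\rho>0$, let $\Omega_{S,\rho}$ be the set of all states with $|s_k-S|\le\rho$ for every $k$. The other coordinates are unrestricted.

**Lemma 8.** *Suppose the game has a regular equilibrium. There are $\rho,c,C>0$ and arbitrarily large $S$ for which $\Omega_{S,\rho}$ carries a locally Lipschitz function $V$ satisfying*
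$$0\le V\le C\Big(1+|w|+\sum_ka_k\Big),\qquad \dot V\le-c\,e^{-2S}\,\dot\Theta .$$
*The second inequality holds almost everywhere along every solution in $\Omega_{S,\rho}$.*

The proof separates time scales in the manner of Fisher and Fuller [FF58]. The angles make the estimate global: each has one attracting root on the circle, whatever the sign of its feedback.

*Proof.* Let $x^*$ be regular. Number all players' actions $i=1,\dots,n$, and regard $p$ as a diagonal matrix.

*Step 1: linear algebra.* Let
$$E(y)=v(\Pi y)+\Pi y-y,\qquad y^*=x^*+v(x^*)\in[0,2]^n .$$
The map $E$ has a global Lipschitz constant $\Lambda\ge1$, and $\Pi y^*=x^*$, $E(y^*)=0$. Since all pure best replies are used at $x^*$, the map $\Pi$ is affine near $y^*$ with derivative $P$. So $E$ is smooth near $y^*$, with Jacobian
$$J=Dv(x^*)P+P-I .$$
If $Jh=0$, applying $P$ and using regularity gives $Ph=0$, and then $h=0$. Thus $J$ is invertible.

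Every principal minor of $J^{-1}-tI$ is a nonzero polynomial in $t$. Choose $p^*\in(0,1/(16\Lambda))$ at which none vanishes, and set $K=(J^{-1}-p^*I)^{-1}$. By Jacobi's identity for the minors of an inverse, all principal minors of $K$ are nonzero. Hence
$$K=J(I+p^*K),\qquad K=LU,\tag{6}$$
with $L$ invertible and lower triangular, and $U$ upper triangular with unit diagonal.

*Step 2: the tuning.* Let $\lambda>0$ be small, to be fixed in Step 4. Until then, all constants are independent of $\lambda$ and $S$. Consider the target values
$$\mu=y^*,\qquad r_i=\lambda^i,\qquad p_k=p^* .$$
By Kronecker's theorem there are $\rho=\rho(\lambda)\le1/4$ and arbitrarily large $S$ such that, throughout $\Omega_{S,\rho}$, every tuning parameter is within $\lambda^{n+1}$ of its target. With $\varepsilon_0=e^{-S}$, we have $\varepsilon_k^2/\varepsilon_0^2\in[1/2,2]$ there.

Define
$$\xi=\mu+r\sin\psi-y^*,\qquad\zeta=U\xi,\qquad\nu=w-K\xi=w-L\zeta .$$
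Then $|\xi_i|\le C\lambda^i$, and
$$\zeta_i=r_i(\sin\psi_i-b_i),\qquad b_i=-\frac1{r_i}\Big(\mu_i-y_i^*+\sum_{j>i}U_{ij}\xi_j\Big),\qquad|b_i|\le C\lambda\le\tfrac12 .$$
Put
$$D_0=|\nu|,\qquad D_i=|\zeta_i|\ \ (1\le i\le n),\qquad D_{n+1}=\sum_ka_k,\qquad D=\sum_{i=0}^{n+1}D_i .$$

Take $S\ge1+1/\lambda$, so that $\delta_k\le\lambda a_k$. Since $y-y^*=\xi+pw$,
$$|F-E(y)|\le C\lambda D,\qquad|F|\le C\sum_{j\le n}D_j+C\lambda D,\qquad|w|\le CD .\tag{7}$$
Also $\dot s_k\le|F_k|/\theta_k$ and $\theta_k\ge\exp(e^{S-1})$. So for $S$ large in terms of $\lambda$, every tuning parameter moves at speed at most $\lambda^{n+1}\varepsilon_0^2D$. Consequently
$$|\dot\xi_i|\le C\varepsilon_0^2\lambda^iD,\qquad|\dot b_i|\le C\varepsilon_0^2\lambda D .\tag{8}$$

*Step 3: triangular inequalities.* We construct $V_0,\dots,V_{n+1}\ge0$ such that, almost everywhere,
$$\varepsilon_0^{-2}\,\dot V_i\le-cD_i+C\sum_{j<i}D_j+C\lambda D .\tag{9}$$

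Let $V_0=|\nu|$. With $y'=y^*+\xi+pK\xi$, write
$$E(y)-w=\big[E(y)-E(y')\big]+\big[E(y')-K\xi\big]-\nu .$$
The first bracket has norm at most $2p^*\Lambda|\nu|\le|\nu|/8$. By (6), the second equals $J(p-p^*I)K\xi+O(|\xi|^2)$, which is $O(\lambda D)$. With (7) and (8), this gives
$$\varepsilon_0^{-2}\dot V_0\le-\tfrac12|\nu|+\tfrac14|\nu|+C\lambda D .$$

Now let $1\le i\le n$. For $|b|\le1/2$, the two roots of $\sin\psi=b$ cut the circle into two arcs with lengths in $[2\pi/3,4\pi/3]$. Let $h_i(\psi,b)$ decrease linearly from $1$ to $0$ along the arc where $L_{ii}(\sin\psi-b)>0$, and increase linearly from $0$ to $1$ along the other. This function is Lipschitz in $(\psi,b)$, and its slopes in $\psi$ have magnitude between $1/5$ and $1/2$.

Set $V_i=h_i(\psi_i,b_i)$. If action $i$ belongs to player $k$, then
$$\dot\psi_i=\varepsilon_k^2\Big(L_{ii}\zeta_i+\sum_{j<i}L_{ij}\zeta_j+\nu_i\Big).$$
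Together with (8), this gives (9) when $\zeta_i\ne0$. When $\zeta_i=0$, the function $V_i$ takes an extreme value. Its derivative is then zero wherever it exists, and (9) again holds.

Finally, let $V_{n+1}=\varepsilon_0\sum_ka_k$. Then $\varepsilon_0^{-2}\dot V_{n+1}\le2|F|-D_{n+1}/2$, and (9) follows from (7).

*Step 4: summation.* With the constants in (9), choose $\kappa=\min(1/2,\,c/(4C))$ and put $V=\sum_i\kappa^iV_i$. Then
$$\varepsilon_0^{-2}\dot V\le-\tfrac c2\kappa^{n+1}D+2C\lambda D .$$
Fixing $\lambda$ small enough gives
$$\dot V\le-c'\varepsilon_0^2D .\tag{10}$$
By (7), $\dot\Theta=|F|\le CD$. The upper bound on $V$ is immediate from its definition. ∎

### 3.5 Conclusion

**Part (a).** Suppose $\Theta\to\infty$. Take a large $S$ from Lemma 8, and consider the time interval during which $|\log\log\Theta-S|\le\rho/2$. By Lemma 7, the state stays in $\Omega_{S,\rho}$ throughout this interval.

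Since $w$ and $a$ are bounded along the trajectory, $V$ is bounded independently of $S$. Hence $\Theta$ increases by at most $Ce^{2S}$ during the interval. But by definition it increases by
$$\exp(e^{S+\rho/2})-\exp(e^{S-\rho/2}),$$
a contradiction for large $S$. So $\Theta$ is bounded, and Lemma 6 applies.

**Part (b).** Use the construction of Lemma 8 for the given equilibrium $x^*$, and fix $S$. Constants may now depend on $S$ and $\lambda$.

There is a state with all $s_k=S$ and $V=0$: solve $h_i=0$ successively for $\psi_n,\dots,\psi_1$, and set $w=0$, $a=0$. By Lemma 8, while a trajectory remains in $\Omega_{S,\rho}$, the total increase of $\Theta$ is at most $CV(0)$. So trajectories starting near this state never leave $\Omega_{S,\rho}$, and $V$ stays small on them.

When $V$ is small, every $h_i\le1/2$, so $h_i$ is comparable to $|\sin\psi_i-b_i|$. Thus $V$ is comparable to $D$. By (10), $D$ decays exponentially, and $|x-x^*|\le CD$. ∎

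## 4. Proof of Theorem 2

Use coordinates $z_k=x_{k1}-x_{k2}\in[-1,1]$, so that $\dot z_k=f_k(z_k,v_k)$. Extend the indices to $\mathbb Z$ by $z_{k+4}=-z_k$. An odd multi-affine function $\varphi:[-1,1]^3\to(-4,4)$ defines a game by
$$v_k=\Big(\frac12+\frac{d_k}8,\ \frac12-\frac{d_k}8\Big),\qquad d_k=\varphi(z_{k-1},z_{k-2},z_{k-3}).$$
Note that $d_{k+4}=-d_k$. Suppose, for a contradiction, that play converges to an equilibrium from every state in every four-player, two-action game in $\mathcal G$.

*Step 1: the rules follow the sign of the payoff difference.* The game with $\varphi(a,b,c)=a$ is connected. Its only equilibrium is $z=0$, which is regular. The limit of a trajectory is a rest point, so $f_l(0,(\frac12,\frac12))=0$ for every $l$.

Suppose $f_k(\hat z,\hat v)=0$ for some $\hat z<1$ and some $\hat v\in(0,1)^2$ with $\hat v_1>\hat v_2$. For small $\eta>0$, and with indices in $\{1,2,3,4\}$, consider the game
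$$v_k=\hat v+\eta\sum_{j\ne k}z_j\,(1,1),$$
$$v_l=(\tfrac12,\tfrac12)+\eta(z_k-\hat z)(1,1)+\eta\sum_{j\ne k,l}z_j\,(1,-1)\qquad(l\ne k).$$
It is connected and has the strict equilibrium $(1,1,1,1)$, so it lies in $\mathcal G$. The point with $z_k=\hat z$ and all other coordinates zero is a rest point but not an equilibrium. This is impossible.

Hence $f_k$ has no zero on the connected set $\{z<1,\ 0<v_2<v_1<1\}$. Invariance gives $f_k(-1,v)\ge0$, so $f_k$ is positive on this set. The same argument applies with the two actions exchanged. By continuity, in every game defined by a function $\varphi$,
$$d_k\ge0\ \Longrightarrow\ \dot z_k\ge0\qquad(k\in\mathbb Z).\tag{11}$$

*Step 2: one game defeats all such rules.* Take
$$\varphi(a,b,c)=a-c+\tfrac12\,b\,\big(ac-\tfrac14\big).$$
This function is strictly increasing in $a$, strictly decreasing in $c$, and zero when $a=c=\frac12$. The game is therefore connected. The linearization at the equilibrium $z=0$ is $d_k=z_{k-1}-z_{k-3}$, which is invertible because $z_{k+4}=-z_k$. So the game lies in $\mathcal G$.

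Let $B_k$ be the box on which $z_{k-1},z_{k-2},z_{k-3}\ge\frac12$, and let $B=\bigcup_kB_k$, a closed set. On $B_k$,
$$d_{k-2}=\varphi(z_{k-3},-z_k,-z_{k-1})>0 .\tag{12}$$
Let $z\in B_k$. We use (11) and (12) in three cases.

- If $d_{k-1},d_{k-3}\ge0$, the vector field lies in the tangent cone of $B_k$.
- If $d_{k-1}<0$, then $z_{k-4}>\frac12$. So $z\in B_{k-1}$ and $d_{k-2},d_{k-3}>0$. The field lies in the tangent cone of $B_{k-1}$.
- If $d_{k-3}<0$, then $d_{k+1}>0$, which forces $z_k>\frac12$. So $z\in B_{k+1}$ and $d_{k-1},d_{k-2}>0$. The field lies in the tangent cone of $B_{k+1}$.

By Nagumo's theorem, $B$ is forward invariant.

At an equilibrium in $B_k$, (12) would give $z_{k-2}=1$. Now $\varphi(1,b,c)\ge\varphi(1,b,1)=3b/8$, so induction gives $z_j=1$ for all $j\ge k-2$. This contradicts $z_{j+4}=-z_j$. Hence $B$ contains no equilibrium, and no trajectory starting in $B$ converges to one. ∎

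## 5. Every finite game

The players test a common list of hypotheses about the game, using small trembles. A player who rejects a hypothesis stops trembling, which makes it fail for the players she affects.

Hypothesis testing in games is due to Foster and Young [FY03]. Using play to communicate is standard in discrete time [HMa10], and gating an ODE by a clock is a familiar device [Br95].

Two points need care. Information may flow in only one direction between two players. Also, a smooth system sometimes accepts a hypothesis only partially. We handle both by making every acceptable hypothesis recommend almost the same strategy.

### 5.1 Selecting an equilibrium

Say that $l$ *affects* $k$ if $u_k$ depends on $l$'s action. Let $A_k$ consist of $k$ and all players with a directed path to $k$ in this graph. The players in $A_k$ form a game $G|A_k$ of their own. The *format* of a game is its ordered list of numbers of actions.

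A completely mixed profile is *$\epsilon$-proper* if $v_{k\alpha}<v_{k\beta}$ implies $x_{k\alpha}\le\epsilon x_{k\beta}$. Limits of such profiles as $\epsilon\to0$ are the *proper equilibria*. Myerson [My78] proved that for $0<\epsilon<1$, every game with at most $m$ actions per player has an $\epsilon$-proper profile with all probabilities at least $\epsilon^m/m$.

We use standard facts on semialgebraic sets [BCR98]: quantifier elimination, piecewise continuity, triangulation, and Puiseux expansion in one variable.

**Lemma 9.** *There is a selection $\sigma(G)$ of a proper equilibrium of each game that is semialgebraic on each format and satisfies $\sigma_k(G)=\sigma_k(G|A_k)$.*

*Proof.* Fix $\epsilon$. Treat the strongly connected components of the graph in turn, each after all components that affect it. Given the strategies already chosen, a component faces a finite game. Let $m$ be the largest number of actions in that component. The $\epsilon$-proper profiles of this game with probabilities at least $\epsilon^m/m$ form a nonempty compact set. Choose its lexicographically least element.

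The resulting profile is $\epsilon$-proper in $G$ and semialgebraic in $(G,\epsilon)$. Its $k$-th part depends only on $G|A_k$. Being bounded and semialgebraic, it has a limit as $\epsilon\to0$. Call this limit $\sigma(G)$. ∎

Although $\sigma$ is discontinuous, it can be recovered from approximations of known accuracy.

**Lemma 10.** *To each $n$-player game $H$ and each $k\le n$ one can assign a strategy $\hat\sigma_{n,k}(H)$ of player $k$ with the following property. For every game $G$ there is $\gamma\in(0,1)$ such that, for all large $n$,*
$$|\hat\sigma_{n,k}(H)-\sigma_k(G)|\le n^{-\gamma}$$
*whenever every $j\in A_k$ has $m_j$ actions in $H$ and $\|H_j-u_j\|_\infty\le1/n$.*

Here $H_j$ is $j$'s payoff function in $H$. The comparison makes sense because $u_j$ depends only on the actions of $A_k$.

*Proof.* Partition the games of each format into finitely many semialgebraic cells on which $\sigma$ is continuous. By triangulation, we may assume that whenever the closure of one cell meets another, the latter has smaller dimension.

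Given $H$, draw an edge $l\to j$ if some change of $l$'s action changes $H_j$ by more than $2/n$. Keep $k$ and the players with a path to $k$, and fix all others at their first action. This gives a game $H'$. Among the games within $1/n$ of $H'$, choose $H''$ in a cell of least dimension. Set $\hat\sigma_{n,k}(H)=\sigma_k(H'')$.

Under the hypothesis, for large $n$ the edges into each $j\in A_k$ are exactly the true ones. So the players kept are $A_k$, and $H'$ is within $1/n$ of $G'=G|A_k$. Therefore $H''$ is within $2/n$ of $G'$, and its cell has dimension at most that of the cell of $G'$.

For large $n$, every cell that comes this close to $G'$ has $G'$ in its closure. Hence the two cells coincide. On that cell, the modulus of continuity of $\sigma$ at $G'$ is semialgebraic and tends to zero. Near zero it is therefore bounded by a positive power of the distance. ∎

### 5.2 The rule

The state is
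$$(\tau,q,q',g,R)\in\mathbb R\times\Delta_m\times\Delta_m\times[0,1]\times\mathbb R^m .$$
Always $\dot\tau=1$. Unless stated otherwise, the other variables are constant and $x=q$.

**Schedule.** The half-line $\tau\ge0$ is divided into *levels* $n=3,4,\dots$, in the same way for all $k$ and $m$. Level $n$ consists of finitely many *slots* of length $5n$, followed by a *free period*. The free period is $n$ times as long as all slots of levels at most $n+1$ together.

In each slot, fix two smooth functions of $\tau$:

- $\pi\in[0,1]$, supported in the interior of the slot and equal to $1$ on its middle three fifths;
- $\beta\ge0$, supported in the middle fifth, whose integral equals the clock reading at the end of the slot. In particular, $\int\beta\ge n$.

Also fix a smooth nondecreasing $\chi$, equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$.

**Proposals.** At level $n$, put $\eta=(2n)^{-n-2}$. Consider pairs $(H,Q)$, where $H$ is an $n$-player game with at most $n$ actions per player and $Q$ is a mixed profile of $H$. In each such format, fix a finite $\eta$-net for the distance $\|H-H'\|_\infty+|Q-Q'|$. The elements of these nets are the *proposals*.

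For a profile $Q$ and $a\in\{1,\dots,n\}^n$, define
$$Q_j^a=\big(1-\tfrac1n\big)Q_j+\tfrac1n\mathbf e_{a_j},$$
where an index beyond the last action denotes the last action. Each $Q_j$ is a convex combination of the points $Q_j^a$. Hence each vertex is an affine combination of these points, with coefficients of total absolute value at most $2n$. So every multi-affine function $h$ of at most $n$ players' strategies satisfies
$$\|h\|_\infty\le(2n)^n\max_a|h(Q^a)| .\tag{13}$$

The level treats the proposals one at a time. For $(H,Q)$, player $k$ does the following.

1. **Reset.** In one slot, $\dot g_k=\beta(1-g_k)$.

2. **Test.** A *pass* consists of one slot for each $a$. There is an initial pass, called block $0$, followed by blocks $1,\dots,n$ of $n/\eta$ passes each. In the slot for $a$,
$$x_k=q_k+\pi\,\kappa_k\,(q_k^a-q_k),\qquad\dot g_k=-\beta\,\Phi_k\,g_k .$$
Here $\kappa_k=1$ in block $0$, and $\kappa_k=\chi(g_k)$ afterwards. If $H$ gives her the wrong number of actions, then $\Phi_k=1$. Otherwise let
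$$\mathrm{err}_k=\max\big\{|q_k-Q_k|,\ |\langle x_k,v_k\rangle-H_k(Q^a)|\big\}.$$
Then $\Phi_k\in[0,1]$ is a smooth function of $(q_k,\langle x_k,v_k\rangle)$, equal to $0$ when $\mathrm{err}_k\le\eta$ and to $1$ when $\mathrm{err}_k\ge2\eta$.

3. **Adopt.** In one slot, $\dot q_k'=\beta\,\chi(g_k)\,(\hat\sigma_{n,k}(H)-q_k')$. She idles here if $H$ gives her the wrong number of actions.

A player with $k>n$ or $m_k>n$ idles through all these slots. After the last proposal there is a **closing slot**, in which
$$\dot q=\beta(q'-q),\qquad\dot R_\alpha=-\beta(R_\alpha+n).$$

**Free period.** Let $\zeta(\tau)\in[0,1]$ be smooth, supported in the interior of the free period, and equal to $1$ except in its first and last unit of time. With $\lambda_\alpha=e^{R_\alpha}/(1+\sum_{\alpha'}e^{R_{\alpha'}})$, set
$$x=q+\zeta\sum_\alpha\lambda_\alpha(\mathbf e_\alpha-q),\qquad\dot R_\alpha=\zeta\Big(v_\alpha-\langle q,v\rangle-\frac1{\log n}\Big).$$

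All formulas reduce to the default near the endpoints of slots and free periods. The rule is therefore $C^\infty$. It preserves its state space, and its solutions exist for all time.

### 5.3 Proof of Theorem 3(a)

Fix $G$ and an initial state. Let $n$ be large, and in particular larger than $N$, all $m_k$, and all differences between the players' clocks.

Whenever one player is in the middle fifth of a slot, all others are in the middle three fifths of the same slot. Thus all updates belonging to a slot occur within that slot on every player's clock. Note also that $q$ is constant while the proposals are treated.

**Claim 1.** *For some proposal, every player reaches the adoption slot with $\chi(g_k)=1$.*

Pad $G$ and $q$ with one-action players, and take a proposal within $\eta$ of the resulting pair. After the reset, every $g_j\ge1-e^{-n}>\frac23$. As long as all $g_j\ge\frac23$, the profile played during anybody's middle fifth is exactly $q^a$. Then $\mathrm{err}_j\le\eta$, so no $g_j$ decreases. This proves the claim.

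Call $j$ *silent* when $g_j\le\frac13$. Silence lasts until the next reset. If $\Phi_j=1$ throughout the middle fifth of a slot, then $j$ becomes silent. Consequently:

(∗) If $j$ is not silent after a test slot, then $H$ gives her $m_j$ actions, and $\mathrm{err}_j<2\eta$ at some time in her middle fifth of that slot.

**Claim 2.** *If $l$ affects $j$ and $l$ is silent after block $i<n$, then $j$ is silent after block $i+1$.*

Suppose not. For two suitable actions $\alpha,\alpha'$ of $l$, the function $u_j(\mathbf e_\alpha,\cdot)-u_j(\mathbf e_{\alpha'},\cdot)$ has sup norm $c>0$, independent of $n$. By (13), there are $a,a'$ differing only in coordinate $l$ such that
$$|u_j(q^a)-u_j(q^{a'})|\ge\frac cn(2n)^{-n}>10\eta .$$
Applying (∗) to block $0$ gives $|H_j(Q^a)-H_j(Q^{a'})|>6\eta$.

During the test, $\sum_k\chi(g_k)$ is nonincreasing and at most $n$. So in some pass of block $i+1$, timed by $j$'s clock, it falls by at most $\eta$. In that pass $l$ does not tremble. The profiles played during $j$'s middle fifths of the slots $a$ and $a'$ therefore differ by at most $2\eta$. Now (∗) gives $|H_j(Q^a)-H_j(Q^{a'})|\le6\eta$, a contradiction.

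**Claim 3.** *If $k$ is not silent in the adoption slot, then $|\hat\sigma_{n,k}(H)-\sigma_k(G)|\le n^{-\gamma}$.*

By Claim 2, nobody in $A_k$ was silent after block $0$. By (∗), each $j\in A_k$ has the correct number of actions, satisfies $|q_j-Q_j|<2\eta$, and satisfies $|u_j(q^a)-H_j(Q^a)|<2\eta$ for all $a$.

Since $u_j$ depends only on $A_k$, it follows that $|u_j(Q^a)-H_j(Q^a)|\le(2N+2)\eta$. By (13),
$$\|H_j-u_j\|_\infty\le\frac{2N+2}{4n^2}\le\frac1n .$$
Lemma 10 now proves the claim.

**Convergence during slots.** By Claim 3, the distance from $q_k'$ to the ball of radius $n^{-\gamma}$ about $\sigma_k(G)$ never increases during level $n$. By Claim 1, it is multiplied by at most $e^{-n}$ at least once. After the closing slot, therefore,
$$|q_k-\sigma_k(G)|\le n^{-\gamma}+4e^{-n}.$$
During the closing slot $q_k$ moves along a segment, and in all slots $|x_k-q_k|\le2/n$. So $x_k$ is within $O(n^{-\gamma})$ of $\sigma_k(G)$ throughout her slots of level $n$, for all large $n$.

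**Convergence during free periods.** Suppose the closing slot ends at clock reading $T$. Before that slot, $|R_\alpha+n|=O(T)$, and the slot multiplies this quantity by $e^{-T}$. Hence, for large $n$ and *whatever the payoff stream*,
$$|R_\alpha+n|\le\tfrac12\quad\text{at the start of the free period.}\tag{14}$$

While any player is in her free period, every other player is either in her own free period or playing her updated $q_j$. As long as all $R_{j\alpha}\le-n+1$, both $x$ and $q$ are thus within $O(n^{-\gamma})$ of the equilibrium $\sigma(G)$. Then
$$v_{j\alpha}-\langle q_j,v_j\rangle\le O(n^{-\gamma})<1/\log n,$$
so no $R_{j\alpha}$ increases. The bound $R_{j\alpha}\le-n+1$ therefore persists, and $|x-q|=O(e^{-n})$.

This proves $x(t)\to\sigma(G)$. Every threshold on $n$ depended only on $G$ and on bounds for $\tau(0)$ and $R(0)$. So convergence is uniform on compact sets of initial states. ∎

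### 5.4 Proof of Theorem 3(b)

We use the potential for continuous-time exponential weights [So09]. Let $\Psi=\log(1+\sum_\alpha e^{R_\alpha})$. Where $\zeta=1$, we have $\dot\Psi\le\langle x-q,v\rangle$, and hence
$$v_\alpha-\langle x,v\rangle\le\frac d{dt}(R_\alpha-\Psi)+\frac1{\log n}.$$
Always $R_\alpha-\Psi\le0$. By (14), one unit of time into the free period we have $\Psi-R_\alpha\le n+O(1)$. So the regret over the first $t$ units of the free period is at most $t/\log n+n+O(1)$.

During slots, regret accrues at rate at most $1$. By the choice of the lengths of the free periods, the total length of the slots up to time $T$ is $o(T)$. The terms $n+O(1)$ sum to at most a constant times that length. The remaining terms sum to $o(T)$ because the level tends to infinity. ∎

### 5.5 Proof of Corollary 4

Each player draws $U_k$ uniformly from $(0,1]$ once, and uses the label $\lceil nU_k\rceil$ at level $n$. Almost surely, the labels are eventually distinct and in a fixed order. This is all that Lemmas 9 and 10 and Claims 1–3 require. Unused labels correspond to the padding players.

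Omit the free periods, and replace the reset, adoption and closing slots by instantaneous assignments. Let $g_k$ take values in $\{0,1\}$. Replace each test slot by repeated play of its mixed strategy, with $\pi=1$.

By Hoeffding's inequality, the number of repetitions can be chosen, as a function of $n$ alone, with the following property. Once $n\ge N$, with probability at least $1-2^{-n}$, every player's average payoff in every test slot of level $n$ is within $\eta/3$ of her expected payoff in that slot. By the Borel–Cantelli lemma, almost surely this holds at all large levels.

At the end of a test slot, player $k$ sets $g_k=0$ if $H$ gives her the wrong number of actions, or if $\mathrm{err}_k$, computed with her average payoff, exceeds $3\eta/2$. At all large levels, a true error of at most $\eta$ never causes rejection, and a true error of at least $2\eta$ always does.

Claims 1–3 therefore hold unchanged. The mixed strategies converge to $\sigma(G)$, with the players ordered by the $U_k$. ∎
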